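\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\FD}{\mathfrak{D}}
\newcommand{\FE}{\mathfrak{E}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Hom}{Hom}
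\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Gieseker spaces and bubble-tree compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compactify moduli spaces of stable vector bundles of any rank on a surface by vector bundles on Fulton--MacPherson degenerations which are trivial on all double lines. This solves a problem of Markushevich, Tikhomirov and Trautmann. The underlying stable reduction theorem holds for every reductive group, and it gives modular resolutions of Uhlenbeck spaces of the affine plane. An interpolating stability relates the new spaces to Gieseker spaces, with a wall-crossing formula governed by Nekrasov's partition function.
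\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Vector bundles on surfaces and their compactifications}
Let $X$ be a smooth connected projective surface over $\BC$ with an ample class $H$. Fix a rank $r\geq1$, a line bundle $\Lambda$ and an integer $n$. Whenever we consider moduli of sheaves on $X$, we assume that
\begin{equation}\tag{$\star$}\label{star}
\text{$\mu$-semistable sheaves of rank $r$, determinant $\Lambda$ and $c_2\leq n$ are $\mu$-stable.}
\end{equation}
This holds, for example, if $r$ and $\Lambda\cdot H$ are coprime. The moduli space of $\mu$-stable vector bundles with $c_2=n$ is usually not compact, because a part of $c_2$ can concentrate at points. There are two standard algebraic compactifications:
\begin{itemize}
\item The Gieseker space, whose boundary consists of torsion-free sheaves. It has a virtual class, but its universal sheaf is not locally free.
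\item The Uhlenbeck space, whose boundary points are pairs of a bundle and a zero-cycle. It exists for other structure groups too, but it is singular and has no universal family.
\end{itemize}

Gauge theory has a third one, the bubble-tree compactification \cite{Tau,Fee}, in which the concentrated curvature reappears as instantons on a tree of four-spheres. Markushevich, Tikhomirov and Trautmann \cite{MTT} proposed an algebraic analogue in rank two, using bundles on Fulton--MacPherson degenerations of $X$. Their boundary bundles can be nontrivial on the double lines, and then they do not descend to a tree of spheres. They posed the problem of finding a compactification whose boundary bundles are trivial on these lines.

\subsection{Bubble trees}
We solve this problem in every rank. A Fulton--MacPherson degeneration $W$ is a blow-up of $X$, called the root, with trees of blown-up projective planes, called bubbles, attached to it. Let $B_n(X)$ be the stack of pairs $(W,E)$, where $E$ is a vector bundle on $W$ of rank $r$, with determinant $\Lambda$ and $c_2=n$, such that
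\begin{itemize}
\item $E$ is trivial on every double line,
\item $E$ is $\mu$-stable on the root,
\item every bubble on which $E$ is trivial has at least two children.
\end{itemize}
By Donaldson's theorem \cite{Don}, the restriction of $E$ to a bubble is an instanton on $S^4$.

\begin{thm}\label{introthm}
The stack $B_n(X)$ is a proper Deligne--Mumford stack with a perfect obstruction theory. If $K_X\cdot H<0$ or $K_X\cong\CO_X$, it is smooth, and the complement of the moduli space of stable bundles on $X$ is a normal crossing divisor.
\end{thm}

This is a special case of Theorems \ref{smooth} and \ref{proper}. The main point is that every degenerating family of sheaves is, formally near a singular point, a family of framed sheaves on $\BP^2$. Framed sheaves map properly to a cone, and the grading of the cone tells us at which scale the next bubble appears.

\subsection{Principal bundles}
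Since no singular sheaves occur on the boundary, the construction is not tied to the general linear group. For every reductive group $G$ we prove a stable reduction theorem, Theorem \ref{stablered}: once the limit of a family of $G$-bundles is chosen at the generic point of $X$, there is a unique stable bubble-tree limit.

On the affine plane this gives, for every semisimple $G$, a resolution of the Uhlenbeck space of framed $G$-bundles by a smooth Deligne--Mumford stack with normal crossing boundary, Theorem \ref{affine}. The resolution carries a universal $G$-bundle. Hence all matter bundles extend to it, and instanton integrals with arbitrary matter are defined, including for the exceptional groups.

On a projective surface, strictly semistable $G$-bundles usually cannot be avoided. We then obtain a quasi-smooth Artin stack of finite type in which every family has a limit, Theorem \ref{projG}. We prove that it is proper and Deligne--Mumford only when all roots are stable.

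\subsection{Interpolation and tautological integrals}
For vector bundles we construct proper stacks $M^m_{n,l}(X)$, $m\geq0$, of sheaves on degenerations with $l$ markings, whose singularities have length at most $m$. They interpolate between the Gieseker space, for $m\gg0$ and $l=0$, and the marked bubble-tree space $B_{n,l}(X)$, for $m=0$. Theorem \ref{wall} compares their tautological integrals. Its outcome, Corollary \ref{wallcor}, has the shape
\[
\mathrm{Gieseker}(X)=\mathrm{Bubble\ trees}(X)+\mathrm{Nekrasov}(\BC^2).
\]
The corrections are inserted at the markings, and they are the polynomial parts of the coefficients of Nekrasov's partition function \cite{Nek,NY}. They vanish for Donaldson invariants, which can therefore be computed with a locally free universal family.

\subsection{Relations to other work}
Our starting point is Nesterov's interpolation between Hilbert schemes of points and Fulton--MacPherson spaces \cite{Nes}. The stability condition and the form of the wall-crossing formula are modelled on his, and for $r=1$ we recover his formula for surfaces. His proof uses Zhou's master space with entangled tails \cite{Zho}. We use a degeneration instead, in which each bubble on the wall acquires a scale. This idea comes from Woodward's scaled curves \cite{Woo}. A different degeneration was used for quasimaps in \cite{CFK}.

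The article \cite{MTT} announces, with sketches of proofs, a separated algebraic space in rank two, which is proper in some cases such as $X=\BP^2$. An example on $\BP^2$ is worked out in \cite{Tra}. X.~Chen \cite{XC} constructs algebraic bubbles for rank two families with singularities of the form $\CO\oplus I$. In gauge theory, an orbifold modification of the bubble-tree space is due to B.~Chen \cite{BC}.

Moduli of $G$-bundles on surfaces were compactified by singular objects in \cite{GS,Bal,BFG}. The partition function of the pure gauge theory for general $G$ was defined on the Uhlenbeck space in \cite{Bra}.

\section{Moduli spaces of $m$-stable sheaves}

\subsection{Preliminaries}
We write $R=\BC[\![\pi]\!]$, with fraction field $K$ and valuation $\nu$. We pass to finite extensions of $K$ without notice. For stacks of finite type over $\BC$, it is enough to check valuative criteria in this form. Generic fibres carry the subscript $K$. Cohomology has rational coefficients.

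\subsection{Fulton--MacPherson degenerations}
A Fulton--MacPherson (FM) degeneration $q\colon W\to X$ is a fibre of the universal family over the Fulton--MacPherson space $X[N]$, for some $N$. Its components $W_v$ are indexed by a tree with root $o$. Each $W_v$ is the blow-up of a surface $\Pi_v$ at finitely many \emph{attaching points}, one for each child of $v$. We have $\Pi_o=X$. For $v\neq o$ we call $v$ a \emph{bubble}. Then $\Pi_v$ is a projective plane with a line $\ell_v$, which avoids the attaching points and is glued to an exceptional curve of the parent. The $\ell_v$ are the \emph{double lines}. The \emph{subtree} of $v$ consists of $v$ and its descendants, and an \emph{end bubble} is a bubble without children. \emph{Markings} are distinct smooth points of $W$.

We use the following standard facts, see \cite{FM}, \cite[Section 2]{KKO} and \cite[Section 3]{CGK}.

\smallskip
(FM1) FM degenerations with $l$ markings form a smooth algebraic stack $\FF_l$ of dimension $2l$, locally of finite type and with affine stabilisers. The singular degenerations form a normal crossing divisor, whose branches at $W$ correspond to the bubbles. A local equation $s_v$ of a branch is the \emph{smoothing parameter} of $v$. An automorphism which is the identity on the parent of $v$ acts on $\Pi_v\setminus\ell_v$ by a translation and a dilation.

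\smallskip
(FM2) Let $p$ be a section of the smooth locus of a family, with relative tangent bundle $T$ along $p$. Let $N$ be a line bundle on the base and $A$ a torsor under $T\otimes N^\vee$. The projective completion of $A$ can be glued to the blow-up of $p$ along $\BP(T)$. This identifies degenerations with a chosen end bubble with the data $(p,N,A)$ on a smaller degeneration. The line $N$ is the normal line of the corresponding branch.

\smallskip
(FM3) A \emph{model} is a family $\CW$ of FM degenerations over $R$. Its generic fibre may be singular. If $\sigma$ is a section of the smooth locus and $0\neq s\in\pi R$, the blow-up of the ideal $I_\sigma+(s)$ is a model with one more end bubble, whose smoothing parameter is $s$. Every end bubble which is smoothed in the generic fibre can be contracted in this way.

Two marked models with the same generic fibre are contractions of a third one. Indeed, add sections which make each of them stable, take the limit of all sections in a Fulton--MacPherson space, and apply the forgetful maps. Under a contraction, a bubble either survives, or maps to a smooth point, or maps into a double line. The contraction is determined by the set of surviving bubbles. The smoothing parameter of a surviving bubble is, up to a unit, the product of those on the path to its nearest surviving ancestor.

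\subsection{Framed sheaves}\label{framed}
Let $\BP^2=\BA^2\sqcup\ell_\infty$. Let $\sM_n$ be the moduli space of torsion-free sheaves $F$ on $\BP^2$ of rank $r$ with $c_2=n$, locally free near $\ell_\infty$ and trivialised on it. We recall from \cite[Chapters 2, 3]{Nak} and \cite{NY} that $\sM_n$ is a smooth fine moduli space of dimension $2rn$. It is empty for $n<0$, and $\sM_0=\{\CO^r\}$. It is the space of stable ADHM data $(B_1,B_2,i,j)$ modulo $\GL_n$, and there is a projective morphism
\[
\varpi\colon\sM_n\to\sU_n
\]
to the affine quotient. The point $\varpi(F)$ records $F^{\vee\vee}$ and the support cycle of $F^{\vee\vee}/F$.

Dilations of $\BA^2$ act by scaling all of $(B_1,B_2,i,j)$ with weight one. So $\sU_n$ is a positively graded cone with vertex $(\CO^r,n\cdot0)$. The function $b=(\operatorname{tr}B_1,\operatorname{tr}B_2)$ changes by $nc$ under translation by $c$. If $F^{\vee\vee}$ is trivial, $b(F)$ is the sum of the points of the cycle.

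Consider a configuration $\xi=(F,p_1,\dots,p_k)\in\sM_n\times(\BA^2)^k$ with $n+k>0$. It is \emph{centred} if $b(F)+\sum p_i=0$. This can be achieved by a unique translation. It is \emph{constant} if $F^{\vee\vee}$ is trivial and all singular points of $F$ and all $p_i$ coincide. A centred configuration is constant if and only if it maps to the vertex of the cone $\sU_n\times(\BA^2)^k$.

\begin{lemma}\label{rescale}
For a centred configuration $\xi$ over $K$ there is $\lambda\in\BQ\cup\{\infty\}$, infinite exactly if $\xi$ is constant, with the following property. If $s\in K^*$ and $\nu(s)\leq\lambda$, the dilate $s^{-1}\xi$ extends over $R$, and its special fibre is constant if and only if $\nu(s)<\lambda$. If $\xi$ itself extends over $R$ with constant special fibre, then $\lambda>0$.
\end{lemma}

\begin{proof}
Choose homogeneous generators $f_j$ of degrees $d_j>0$ for the coordinate ring of the cone. Put $\lambda=\min_j\nu(f_j(\xi))/d_j$, and use that $\varpi$ is proper.
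\end{proof}

\subsection{Admissible sheaves}

\begin{defn}
A coherent sheaf $E$ of constant rank on a marked FM degeneration is \emph{admissible} if
\begin{enumerate}
\item it is torsion-free on the smooth locus,
\item it is locally free near the double lines and the markings,
\item it is trivial on every double line.
\end{enumerate}
Families of admissible sheaves are required to be flat over the base.
\end{defn}

A bundle which is trivial on a $(-1)$-curve descends to the blow-down. So $E|_{W_v}$ is the pullback of a torsion-free sheaf $E_v$ on $\Pi_v$, locally free at the attaching points. We call $n_v=c_2(E_v)$ the \emph{charge} of $v$, and $\sum_vn_v$ the total charge. On a bubble, $n_v=-\chi(E_v(-1))\geq0$, with equality only if $E_v$ is trivial. By constancy of Euler characteristics, the charge of a subtree is locally constant along the corresponding branch. If the determinant is fixed, the total charge is locally constant too.

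For a smooth point $x$, let $\len_x(E)$ be the length of $E^{\vee\vee}/E$ at $x$. The \emph{special points} of $\Pi_v$ are the attaching points, the markings and the points of positive length. A bubble is \emph{constant} if $E_v^{\vee\vee}$ is trivial and $\Pi_v$ has at most one special point.

\begin{lemma}\label{coh}
Let $E,E'$ be admissible. The fibre of the restriction
\[
R\Hom(E,E')\to R\Hom(E_o,E'_o)
\]
is filtered by the complexes $R\Hom(E_v,E'_v(-1))$, $v\neq o$, and these are concentrated in degree one. In particular, the restriction is injective on $\Hom$ and bijective on $\Ext^i$ for $i\geq2$.
\end{lemma}

\begin{proof}
The ideal of the root in $\CO_W$ is filtered by the sheaves $\CO_{W_v}(-\ell_v)$. Tensor this filtration with the perfect complex $R\mathcal{H}om(E,E')$. Both $E_v$ and $E'_v$ are trivial on $\ell_v$, hence on a general line of $\Pi_v$. Therefore
\[
\Hom(E_v,E'_v(-1))=0,\qquad \Ext^2(E_v,E'_v(-1))=\Hom(E'_v,E_v(-2))^*=0.\qedhere
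\]
\end{proof}

For a model $\CW$, let $\eta$ be the generic point of the root of the special fibre. Its local ring $\CO_\eta$ is the local ring of $X_R$ at the generic point of the special fibre, so it does not depend on the model.

\begin{lemma}\label{poles}
\leavevmode
\begin{enumerate}
\item Let $\CE,\CE'$ be families of admissible sheaves on a model. A homomorphism $\phi\colon\CE_K\to\CE'_K$ which is regular at $\eta$ extends over $R$.
\item Let $V\subset\BP^2_R$ be an open set containing $\ell_\infty\times\Spec R$. Let $\CE,\CE'$ be $R$-flat coherent sheaves on $V$, whose special fibres are locally free and trivial on $\ell_\infty$. If the restriction of $\phi\colon\CE_K\to\CE'_K$ to $\ell_\infty$ extends over $R$, so does $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a\geq0$ be minimal such that $\pi^a\phi$ extends, and suppose $a>0$. Then $\pi^a\phi$ is nonzero on the special fibre. In case (1) it vanishes on the root, contradicting Lemma \ref{coh}. In case (2) it vanishes on $\ell_\infty$. A general line of the special fibre lies in $V$, and both sheaves are trivial on it. So $\pi^a\phi$ vanishes on a general line, which is again a contradiction.
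\end{proof}

\subsection{Stability}

\begin{defn}\label{stab}
Let $m\geq0$. An admissible sheaf is \emph{$m$-semistable} if
\begin{enumerate}
\item $\len_x(E)\leq m$ for all $x$,
\item on every bubble of charge zero, the markings and the children number at least two in total,
\item every unmarked end bubble has charge at least $m$.
\end{enumerate}
An unmarked end bubble of charge $m$ is \emph{critical}. The sheaf is \emph{$m$-stable} if it is $m$-semistable and has no critical bubbles.
\end{defn}

We record some immediate consequences for an $m$-semistable sheaf. Every unmarked subtree has positive charge, which is at least $m$. If its charge is exactly $m$, it is a chain with all the charge on the end bubble, so by (2) it is a single critical bubble. A constant bubble has positive charge by (2). Its only special point is then a singular point of the sheaf, so it is critical by (1) and (3). Conversely, the absence of constant bubbles implies (2).

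\subsection{Moduli spaces}
Let $\CM^m_{n,l}$ be the stack of $m$-semistable sheaves $E$ of rank $r$ and total charge $n$ on FM degenerations with $l$ markings, with $E_o$ $\mu$-stable, together with an isomorphism $\det E\cong q^*\Lambda$. Let
\[
M^m_{n,l}=M^m_{n,l}(X)\subset\CM^m_{n,l}
\]
be the substack of $m$-stable sheaves. By Bogomolov's inequality, $n_o$ is bounded below. For $m\gg0$ and $l=0$ there are therefore no bubbles and no restrictions on lengths, and we get the Gieseker stack $M_n$ of stable sheaves with a fixed determinant isomorphism. At the other extreme,
\[
B_{n,l}:=M^0_{n,l},\qquad B_n(X)=B_{n,0},
\]
parametrises vector bundles.

\begin{prop}\label{algebraic}
The stack $\CM^m_{n,l}$ is algebraic and of finite type, and $M^m_{n,l}$ is an open Deligne--Mumford substack.
\end{prop}

\begin{proof}
Flat families of coherent sheaves on the universal family over $\FF_l$ form an algebraic stack, and a determinant isomorphism is a representable datum. We check that the conditions are open. For admissibility this follows from properness of the family and rigidity of the trivial bundle on $\BP^1$.

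The number $\len_x(E)$ is the length at $x$ of $\mathcal{E}xt^1(E,\CO)$. This sheaf commutes with base change, because $E$ has projective dimension at most one. So condition (1) is open. Smoothing a bubble merges it with its parent and adds the charges. This preserves (2), (3) and the strict form of (3).

By the Mehta--Ramanathan theorem \cite[Theorem 7.2.1]{HL}, a $\mu$-semistable $E_o$ is semistable on a general curve in $|aH|$, $a\gg0$. We may take the curve disjoint from the special points. Semistability on this curve is open and implies $\mu$-semistability of the root. By (\ref{star}), $\mu$-stability of the root is therefore open.

The sheaves $E_o$ are bounded, since they are $\mu$-stable with $c_2\leq n$. The total charge of the bubbles is bounded, so (2) allows only finitely many trees. The sheaves on the bubbles are parametrised by the spaces $\sM_{n_v}$. Hence the stack is of finite type.

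Finally, let $E$ be $m$-stable. The automorphisms over the identity of $W$ form the group $\mu_r$, by Lemma \ref{coh}. An automorphism which preserves every component, and is trivial on the parent of $v$ and on the sheaf there, fixes the configuration on $\Pi_v$. So it fixes the centre of this configuration, and it is a dilation fixing a point of the cone other than the vertex. There are finitely many such dilations. By induction along the tree, the stabiliser is finite.
\end{proof}

\subsection{Obstruction theory and smoothness}

\begin{thm}\label{smooth}
The complex $R\Hom(E,E)_0[1]$ defines a perfect obstruction theory of $\CM^m_{n,l}$ relative to $\FF_l$. Hence $M^m_{n,l}$ has a virtual class of dimension
\[
2rn-(r-1)\Lambda^2-(r^2-1)\chi(\CO_X)+2l.
\]
Suppose $\Ext^2(E_o,E_o)_0=0$ for all roots which occur, as is the case if $K_X\cdot H<0$ or $K_X\cong\CO_X$. Then $M^m_{n,l}$ is smooth, and the locus $W\neq X$ is a normal crossing divisor.
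\end{thm}

\begin{proof}
We have $Rq_*\CO_W=\CO_X$. The derived stack of sheaves with fixed determinant has relative tangent complex $R\Hom(E,E)_0[1]$, and it induces an obstruction theory on its truncation \cite{STV}. By Lemma \ref{coh}, $\Ext^i(E,E)_0$ vanishes for $i\neq1,2$, and
\[
\Ext^2(E,E)_0=\Ext^2(E_o,E_o)_0=\Hom(E_o,E_o\otimes K_X)_0^*.
\]
So the theory is perfect, and \cite{BF} gives the virtual class. Each bubble contributes $2rn_v$ to its dimension. If the obstructions vanish, the map to $\FF_l$ is smooth, and we conclude by (FM1).
\end{proof}

\section{Properness}

\begin{thm}\label{proper}
The stack $M^m_{n,l}$ is proper for all $m$ and $l$.
\end{thm}

\subsection{The local model}

\begin{lemma}\label{local}
Let $\CE$ be a finitely generated $R$-flat module over $R[\![u_1,u_2]\!]$, such that $E=\CE/\pi\CE$ is torsion-free of rank $r$ and of colength $n$ in $E^{\vee\vee}$. Then $\CE$ is the completion at the origin of a family $\CF\in\sM_n(R)$, whose special fibre $F$ is a subsheaf of $\CO^r$ with cokernel supported at the origin.
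\end{lemma}

\begin{proof}
The module $E^{\vee\vee}$ is free. Choose a basis, and let $F$ be the kernel of $\CO_{\BP^2}^r\to E^{\vee\vee}/E$. The sheaf $\mathcal{H}om(F,F)$ has finite colength in a trivial bundle, so $H^2(\mathcal{H}om(F,F)(-1))=0$. By the local-to-global spectral sequence, the map
\begin{equation}\label{surj}
\Ext^1(F,F(-1))\to H^0(\mathcal{E}xt^1(F,F))=\Ext^1(E,E)
\end{equation}
is surjective.

Suppose we have a framed family over $R/\pi^j$ and an isomorphism of its completion with $\CE/\pi^j$. The family lifts to $R/\pi^{j+1}$ because $\sM_n$ is smooth. Its lifts form a torsor under the source of (\ref{surj}), and the lifts of the module $\CE/\pi^j$ form a torsor under the target. So we can choose the lift such that the isomorphism lifts as well. In the limit we obtain an $R$-point of $\sM_n$ and the required isomorphism.
\end{proof}

\subsection{Bubbling}
Let $\CE$ be a family of admissible sheaves on an unmarked model $\CW$, with special fibre $(W,E)$. Suppose we are given finitely many sections of the smooth locus. They may meet each other and the singular points of the sheaf. We count their intersections with $W$ as markings, and so as special points. For a smooth point $x\in W$, put $n_x=\len_x(E)$, and let $k_x$ be the number of sections through $x$.

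\begin{prop}\label{bubble}
If $n_x+k_x>0$, there are a section $\sigma$ through $x$ and $\lambda\in\BQ_{>0}\cup\{\infty\}$ with the following properties.
\begin{enumerate}
\item Let $s\neq0$ and $0<\nu(s)\leq\lambda$. Then $\CE|_{\CW\setminus x}$ extends to a family of admissible sheaves on the blow-up of $I_\sigma+(s)$. The new bubble has charge $n_x$, and the $k_x$ sections meet it away from its double line. It is constant if and only if $\nu(s)<\lambda$.
\item If $\lambda=\infty$, then $\CE_K$ has length $n_x$ at $\sigma_K$, and the $k_x$ sections are equal to $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify $\widehat\CO_{\CW,x}$ with $R[\![u_1,u_2]\!]$, and let $\CF$ be given by Lemma \ref{local}. Together with the sections through $x$, it forms a configuration $\xi$ over $R$, whose special fibre is centred and constant. After translating the coordinates by an element of $\pi R^2$, we may assume that $\xi$ is centred. Let $\sigma$ be the section $u_1=u_2=0$, and let $\lambda>0$ be given by Lemma \ref{rescale}. Then (2) holds.

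For (1), let $\CF'\in\sM_{n_x}(R)$ be the extension of $s^{-1}\CF_K$. Let $f\colon Z\to\BP^2_R$ be the blow-up of the ideal $(u_1,u_2,s)$. The dilation $u\mapsto u/s$ defines a second morphism
\[
h\colon Z\to\BP^2_R.
\]
It is an isomorphism over $\BA^2_R$, it maps the bubble isomorphically onto the special fibre, and it contracts the root onto $\ell_\infty$. Since $\CF'$ is locally free near $\ell_\infty$ and trivial on it, $h^*\CF'$ is a family of admissible sheaves. It is trivial on the root, and on the bubble it is the special fibre of $\CF'$.

Over $K$ we have an isomorphism $h^*\CF'\cong f^*\CF$ which respects the framings. By Lemma \ref{poles}(2), it extends, together with its inverse, to the complement of the bubble.

Now let $\CW'\to\CW$ be the blow-up of $I_\sigma+(s)$. The base changes of $\CW'$ and $Z$ to $\Spec R[\![u_1,u_2]\!]$ coincide. On this scheme, $h^*\CF'$ agrees with $\CE$ away from the bubble. The projection from this scheme to $\CW'$ is flat and is an isomorphism over the bubble. Coherent sheaves glue along such a map \cite{MB}, so $h^*\CF'$ and $\CE|_{\CW\setminus x}$ define a sheaf on $\CW'$. The configuration on the new bubble is the special fibre of $s^{-1}\xi$, and (1) follows from Lemma \ref{rescale}.
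\end{proof}

On the component containing $x$, this operation replaces the sheaf near $x$ by its double dual and turns $x$ into an attaching point. So the old components keep their double duals and their special points.

Call a smooth point $x$ of either fibre \emph{$m$-bad} if $n_x>m$, or $k_x\geq2$, or both $n_x$ and $k_x$ are positive.

\begin{cor}\label{iterate}
Suppose the generic fibre has no $m$-bad points. After finitely many blow-ups as above, the special fibre has none either. The new bubbles are not constant, and the new unmarked end bubbles have charge greater than $m$. The subtree created over a point $x$ has charge $n_x$.
\end{cor}

\begin{proof}
At an $m$-bad point $x$ we have $\lambda<\infty$, by Proposition \ref{bubble}(2). Blow up with $\nu(s)=\lambda$. The new bubble is not constant, so each of its points $x'$ satisfies $n_{x'}+k_{x'}<n_x+k_x$. Hence the process terminates. A new unmarked end bubble comes from a point with $k_x=0$, and so with $n_x>m$.
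\end{proof}

\subsection{Existence of limits}

\begin{prop}\label{exist}
Let $E_K$ be an $m$-stable sheaf on a marked degeneration $W_K$. Let $\CE_o$ be an $R$-flat extension of its root sheaf to $X_R$, with torsion-free special fibre. Then $E_K$ extends to an $m$-stable family over $R$ which agrees with $\CE_o$ at $\eta$.
\end{prop}

\begin{proof}
We construct the model one component of $W_K$ at a time. Start with $(X_R,\CE_o)$, take the markings and attaching points of the root as sections, and apply Corollary \ref{iterate}. Afterwards the sections are disjoint, and the sheaf is locally free along them.

Let $p$ be a section at which a bubble $v$ of $W_K$ has to be attached. Choose $R$-bases of the relative tangent space and of the fibre of the sheaf along $p$. They turn the sheaf, the markings and the attaching points of $v$ into a configuration over $K$, well defined up to translation and dilation. It is not constant, since $E_K$ is $m$-stable. By Lemma \ref{rescale}, we can choose the coordinates such that it extends over $R$ with non-constant special fibre. Glue $\BP^2_R$ to the blow-up of $p$ by (FM2), and glue the sheaves by the framing. Apply Corollary \ref{iterate} again, and continue until $W_K$ is exhausted.

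In the resulting special fibre the sheaf is admissible and all lengths are at most $m$. Every bubble was non-constant when it was created, and it stays so. An unmarked end bubble either comes from Corollary \ref{iterate}, or is the whole special fibre of an unmarked end bubble of $W_K$. In both cases its charge exceeds $m$.
\end{proof}

\subsection{Uniqueness of limits}\label{unique}
Let $(\CW_i,\CE_i)$, $i=1,2$, be $m$-semistable families with the same marked generic fibre and the same stalk at $\eta$. Denote their special fibres by $(W_i,E_i)$. We first place them under a common model which carries a vector bundle.

Let $w_1,\dots,w_a$ be the singular points of the generic sheaf, with lengths $m_1,\dots,m_a$, and regard them as sections. The double dual $\CE_i^{\vee\vee}$ is a family of admissible sheaves, because a reflexive sheaf on a regular threefold has torsion-free restriction to a smooth divisor. The map $E_i\to\CE_i^{\vee\vee}|_{W_i}$ is injective, so $\CE_i^{\vee\vee}/\CE_i$ is finite and flat over $R$. Hence
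\begin{equation}\label{length}
\len_x(E_i)=\len_x(\CE_i^{\vee\vee}|_{W_i})+\sum_{w_j\ni x}m_j.
\end{equation}
Apply Corollary \ref{iterate} with $m=0$ to $\CE_i^{\vee\vee}$, using the markings and the $w_j$ as sections. We get a vector bundle on a blow-up of $\CW_i$. By (FM3), the two blow-ups are contractions of a common model $\CW$, in which all these sections are disjoint. The pullbacks of the two bundles are trivial on the double lines. By Lemma \ref{poles}(1) they coincide, and we denote them by $\CV$.

Let $W$ be the special fibre of $\CW$. Give each bubble of $W$ the \emph{weight} equal to its charge for $\CV$, and give the point $w_j\cap W$ the weight $m_j$. By the construction and (\ref{length}), the contraction $W\to W_i$ has the following properties.
\begin{enumerate}
\item[(a)] The preimage of a smooth point $x$ has total weight $\len_x(E_i)$.
\item[(b)] On a surviving bubble $v$, we have $\CV_v=(E_i)_v^{\vee\vee}$.
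\item[(c)] A bubble which maps into a double line has weight zero, and contains no marking and no $w_j$.
\end{enumerate}

\begin{lemma}\label{compare}
The same bubbles of $W$ survive as non-critical bubbles in $W_1$ and in $W_2$.
\end{lemma}

\begin{proof}
Let $v$ be a bubble of $W$. Call a point of $\Pi_v$ \emph{occupied} if it is a marking, or lies on some $w_j$, or is the attaching point of a subtree which is marked or has positive weight. Call $v$ \emph{essential} if $\CV_v$ is nontrivial or $\Pi_v$ has at least two occupied points. Call $v$ \emph{heavy} if its subtree is marked or has weight greater than $m$. These notions do not involve $i$. We claim that the non-critical bubbles of $W_i$ are exactly the essential heavy ones.

Suppose $v$ survives. Every subtree of $W_i$ is marked or has positive charge. So by (a) the occupied points of $\Pi_v$ are its special points for $E_i$. By (a)--(c), the weight of the subtree of $v$ is its charge in $W_i$. Thus $v$ is essential if and only if it is not constant, and heavy if and only if it is not critical. A non-critical bubble is not constant, so the claim holds for $v$.

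Suppose $v$ maps to a smooth point $x$. If $x$ is not a marking, $v$ is not heavy, by (a). If $x$ is a marking, its preimage has weight zero and contains only one marking, so $v$ is not essential.

Finally, suppose $v$ maps into a double line. By (c), $\CV_v$ is trivial, and only the point leading to the surviving bubble beyond that line can be occupied. So $v$ is not essential.
\end{proof}

\begin{cor}\label{sep}
Two $m$-stable families with the same marked generic fibre and the same stalk at $\eta$ are isomorphic, by an isomorphism extending the given one.
\end{cor}

\begin{proof}
The models agree by Lemma \ref{compare} and (FM3). The sheaves then agree by Lemma \ref{poles}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{proper}]
Take a $K$-point of $M^m_{n,l}$. By Langton's theorem \cite{Lan}, its root sheaf has an $R$-flat extension with torsion-free $\mu$-semistable special fibre. By (\ref{star}) this fibre is $\mu$-stable. After multiplying the extension by a suitable power of $\pi^{1/r}$, the determinant isomorphism is regular and invertible at $\eta$. Proposition \ref{exist} gives an $m$-stable family, and the determinant isomorphism extends by Lemma \ref{poles}(1).

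Let $\phi$ be an isomorphism between the generic fibres of two $R$-points. Choose $a$ such that $\pi^a\phi$ is regular at $\eta$ with nonzero reduction. This reduction is a nonzero map between two $\mu$-stable sheaves of the same slope, defined outside a finite subset of $X$. So it is generically invertible. Taking determinants gives $a=0$. Thus $\phi$ identifies the stalks at $\eta$, and Corollary \ref{sep} applies.
\end{proof}

\section{Principal bundles}

\subsection{Stable reduction}
Let $G$ be a reductive group. For a $G$-bundle $P$ and a representation $\theta$, let $P(\theta)$ be the associated vector bundle.

\begin{defn}
A \emph{tree bundle} is a $G$-bundle on a marked FM degeneration which is trivial on every double line. It is \emph{stable} if on every bubble where it is trivial, the markings and the children number at least two in total.
\end{defn}

Fix a faithful representation $\rho\colon G\to\GL_r$. The variety $\GL_r/G$ is affine, so every map to it from a connected proper variety is constant. Hence $P$ is trivial on a double line or on a bubble if and only if $P(\rho)$ is. In other words, $P$ is a stable tree bundle if and only if $P(\rho)$ is admissible and $0$-stable.

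Choose a closed equivariant embedding of $\GL_r/G$ into a representation $\theta$ of $\GL_r$. A reduction of a vector bundle $\CV$ to $G$ is then a section of $\CV(\theta)$ which lies in the closed subbundle with fibre $\GL_r/G$.

\begin{thm}\label{stablered}
Let $P_K$ be a stable tree bundle over $K$. Fix an extension of $P_K$ from the generic point of $X_K$ to $\Spec\CO_\eta$. After a finite extension of $K$, there is a unique stable tree bundle over $R$ which has generic fibre $P_K$ and induces the given extension.
\end{thm}

\begin{proof}
The root of $P_K(\rho)$ and its extension at $\eta$ determine a reflexive sheaf on $X_R$. It is $R$-flat with torsion-free special fibre. Proposition \ref{exist} and Corollary \ref{sep}, which do not use stability of the root, give a unique $0$-stable extension $\CV$ of $P_K(\rho)$.

The reduction to $G$ is a section of the admissible bundle $\CV(\theta)$ over $K$, regular at $\eta$. By Lemma \ref{poles}(1) it extends, and the extension is unique. It stays in the closed subbundle because the model is flat over $R$.
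\end{proof}

\subsection{Projective surfaces}
From now on $G$ is semisimple. The root of a tree bundle descends to a $G$-bundle $P_o$ on $X$: the vector bundle descends, and the reduction extends over the attaching points by Hartogs' theorem. Recall that $P_o$ is \emph{stable} if, for every reduction to a proper parabolic subgroup outside a finite set, every nontrivial dominant character gives a line bundle of negative degree. Semistability is defined with the weak inequality. It is equivalent to $\mu$-semistability of $\ad P_o$, and it implies $\mu$-semistability of $P_o(\rho)$ \cite{RR}.

Let $B^G_n(X)$ be the stack of unmarked stable tree bundles with semistable root, such that $P(\rho)$ has total charge $n$.

\begin{thm}\label{projG}
The stack $B^G_n(X)$ is algebraic and of finite type, and it has a quasi-smooth derived enhancement. Every $K$-point extends over $R$ after a finite extension. If $K_X\cdot H<0$, the stack is smooth with normal crossing boundary. An open and closed substack on which all roots are stable is a proper Deligne--Mumford stack with a virtual class.
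\end{thm}

\begin{proof}
Algebraicity and boundedness follow as in Proposition \ref{algebraic}, since reductions of a given vector bundle form a scheme of finite type. The tangent complex relative to $\FF_0$ is $R\Gamma(W,\ad P)[1]$. By Lemma \ref{coh}, its top cohomology is
\[
H^2(W,\ad P)=H^0(X,\ad P_o\otimes K_X)^*,
\]
which vanishes if $K_X\cdot H<0$.

Balaji's semistable reduction theorem \cite{Bal} states that, after a finite extension, a semistable $G$-bundle on $X_K$ extends over the complement of a finite set in the special fibre, with semistable limit. Together with Theorem \ref{stablered}, this gives the existence of limits.

Suppose now that the roots are stable. They have finite automorphism groups, so the stabilisers are finite, as in Proposition \ref{algebraic}. For separatedness, it remains to show that an isomorphism $\phi$ between the generic fibres of two families $P_1,P_2$ is regular at $\eta$.

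If it is not, the Cartan decomposition over the strict henselisation of $\CO_\eta$ puts $\phi$ in the double coset of $\chi(\pi)$, for a cocharacter $\chi\neq0$. Let $-a<0$ be the lowest weight of $\chi$ on the Lie algebra $\mathfrak g$. The reduction of $\pi^a\mathrm{Ad}(\phi)$ is a map $\ad P_{1,o}\to\ad P_{2,o}$, defined outside a finite set. Its image is generically conjugate to the weight space $\mathfrak g_{-a}$. Both bundles are semistable of degree zero, so the saturated image has degree zero. The stabiliser of $\mathfrak g_{-a}$ is a proper parabolic subgroup, and it acts on $\det\mathfrak g_{-a}$ by a nontrivial dominant character. This contradicts the stability of $P_{2,o}$.
\end{proof}

\subsection{Affine plane}
Let $\Bun^G_n$ be the moduli space of $G$-bundles on $\BP^2$, trivialised on $\ell_\infty$, with $c_2(P(\rho))=n$. It maps to the locally free locus of $\sU_n$. We will see that this map is a closed embedding. By the \emph{Uhlenbeck space} $\sU^G_n$ we mean the closure of the image in $\sU_n$, compare \cite{BFG}.

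Let $B^G_n(\BA^2)$ be the stack of unmarked stable tree bundles of total charge $n$ on FM degenerations of $\BP^2$, with all bubbles over $\BA^2$, together with a trivialisation on $\ell_\infty$.

\begin{thm}\label{affine}
The stack $B^G_n(\BA^2)$ is a smooth Deligne--Mumford stack of finite type, in which the complement of $\Bun^G_n$ is a normal crossing divisor. There is a proper morphism
\[
B^G_n(\BA^2)\to\sU^G_n
\]
which is an isomorphism over $\Bun^G_n$. For every representation $\theta$ of $G$, the spaces $H^1(W,P(\theta)(-\ell_\infty))$ form a vector bundle on $B^G_n(\BA^2)$.
\end{thm}

\begin{proof}
The proof of Lemma \ref{coh}, applied to the root as well as to the bubbles, shows that $R\Gamma(W,P(\theta)(-\ell_\infty))$ is concentrated in degree one. This gives the last claim. For the adjoint representation it shows that the stack is smooth over $\FF_0$. Finite type and finite stabilisers follow as before. In particular, $\Bun^G_n$ is dense.

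Consider an $R$-point with generic point in $\Bun^G_n$. The root of $P(\rho)$ extends to a reflexive sheaf on $\BP^2_R$, which is an $R$-point of $\sM_n$. So the coordinate functions of $\sU_n$ have no poles along the boundary divisor. Since the stack is smooth, they extend and define a morphism to $\sU_n$. The special fibre of the reflexive sheaf has double dual $P_o(\rho)$. If there are bubbles, this bundle has $c_2<n$. Hence the preimage of the locally free locus is exactly $\Bun^G_n$.

By Lemma \ref{poles}(2), a framed isomorphism over $K$ is regular at $\eta$. So the stack is separated, by Theorem \ref{stablered}. For properness, it is enough to treat a $K$-point of the dense open substack $\Bun^G_n$ whose image in $\sU_n$ extends over $R$. As $\varpi$ is proper, $P_K(\rho)$ extends to a framed family. The reduction to $G$ is constant on $\ell_\infty$, so it is regular at $\eta$ by Lemma \ref{poles}(2). Theorem \ref{stablered} now gives a limit. Its bubbles lie over the singular points of the framed family, which are in $\BA^2$.

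Finally, two reductions of a framed bundle $\CV$ which agree on $\ell_\infty$ differ by a section of $\CV(\theta)(-1)$, so they are equal. Thus $\Bun^G_n$ maps to the locally free locus by a proper monomorphism, that is, by a closed embedding.
\end{proof}

The product of $(\BC^*)^2$ with a maximal torus of $G$ acts on $B^G_n(\BA^2)$. Its fixed locus lies over the vertex of $\sU_n$, so it is proper. Equivariant integrals of characteristic classes of the bundles in Theorem \ref{affine} are therefore defined by localisation, for every $G$.

\section{Tautological integrals and the $I$-function}

\subsection{Descendents}
We return to sheaves of rank $r$. Let $\CE$ be the universal sheaf on the universal degeneration $\CW\to M^m_{n,l}$. For $\gamma\in H^*(X)$, define
\[
\tau_d(\gamma)=\int_{\CW/M^m_{n,l}}\ch_d(\CE)\cdot q^*\gamma .
\]
Integration along the fibres is defined because the family is flat and proper. It commutes with base change and is additive over the components of the fibres. To avoid signs, we take all classes $\gamma$ of even degree.

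A marking $p_i$ gives a map $\ev_i$ to $X$ and two vector bundles: the tangent bundle $\BT_i=T_{p_i}W$ of rank two, and $\BE_i=E|_{p_i}$ of rank $r$. A \emph{marking class} is a polynomial in their Chern classes and in the classes $\ev_i^*\gamma$.

\begin{defn}
Given $d_j$ and $\gamma_j$ indexed by a finite set $J$, put $\tau_J=\prod_{j\in J}\tau_{d_j}(\gamma_j)$. For a marking class $\beta$, we define
\[
\langle\tau_J\mid\beta\rangle^m_{n,l}=\int_{[M^m_{n,l}]^\vir}\tau_J\cdot\beta .
\]
\end{defn}

\subsection{Definition of the $I$-function}
Let $m\geq1$. The group $\GL_2\times\GL_r$ acts on $\sM_m$ through the plane and the framing. Denote the Chern roots of its two standard representations by $\epsilon_1,\epsilon_2$ and $a_1,\dots,a_r$. The universal framed sheaf $\CF$ gives equivariant classes $\tau_d^\loc=\int_{\BP^2}\ch_d(\CF)$ of complex degree $d-2$. For a monomial $\alpha$ in these classes, the localised integral
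\[
Z_m(\alpha)(\epsilon_1,\epsilon_2,a)=\int_{\sM_m}\alpha\ \in\BQ(\epsilon_1,\epsilon_2,a)
\]
is a coefficient of Nekrasov's partition function with descendents. It is an explicit sum over $r$-tuples of partitions \cite{Nek,NY}.

\begin{defn}
The \emph{$I$-function} $I_m(\alpha)$ is the coefficient of $z^0$ in the expansion at $z=\infty$ of
\[
(\epsilon_1+z)(\epsilon_2+z)\cdot Z_m(\alpha)(\epsilon_1+z,\epsilon_2+z,a).
\]
\end{defn}

\subsection{The $I$-function as a proper integral}
Let $\sM^c_m\subset\sM_m$ be the locus of centred sheaves, so that $\sM_m=\sM^c_m\times\BA^2$. Let $\sM^0_m\subset\sM^c_m$ be the locus of constant ones. Define
\[
\overline\sM_m=\big[\big((\sM^c_m\times\BA^1)\setminus(\sM^0_m\times0)\big)/\BC^*\big],
\]
where $\BC^*$ acts by dilation on $\sM^c_m$ and with weight one on the coordinate $y$ of $\BA^1$. This is a smooth Deligne--Mumford stack of dimension $2rm-2$. It is proper, since it is proper over the weighted projective stack of the cone $\sU_m\times\BA^1$. The classes $\tau_d^\loc$ are equivariant for dilations, so they descend to $\overline\sM_m$.

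\begin{lemma}\label{Ilemma}
We have $I_m(\alpha)=\int_{\overline\sM_m}\alpha$. In particular, $I_m(\alpha)$ is a polynomial of degree $\deg\alpha-(2rm-2)$, symmetric in the $\epsilon_i$ and in the $a_j$.
\end{lemma}

\begin{proof}
Let an auxiliary torus with weight $z$ act on the plane by scalars. This shifts $\epsilon_i$ to $\epsilon_i+z$. On $\overline\sM_m$ the action is equivalent to scaling $y$ with weight $-z$. So the fixed locus consists of the fixed locus in $\{y\neq0\}=\sM^c_m$ and the divisor $D=\{y=0\}$. Moreover, $\alpha|_D$ does not involve $z$, and the normal bundle of $D$ has first Chern class $c-z$, with $c$ independent of $z$. The localisation formula \cite{GP} gives
\[
\Big(\int_{\overline\sM_m}\alpha\Big)(\epsilon+z,a)=(\epsilon_1+z)(\epsilon_2+z)\,Z_m(\alpha)(\epsilon+z,a)+\int_D\frac{\alpha}{c-z}.
\]
The left side is a polynomial, and the last term contains only negative powers of $z$. Take the coefficient of $z^0$.
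\end{proof}

We can therefore evaluate an $I$-function on the Chern roots of $\BT_i$ and $\BE_i$. This defines marking classes
\[
I_m(J)_i=\ev_i^*\Big(\prod_{j\in J}\gamma_j\Big)\cdot I_m\Big(\prod_{j\in J}\tau^\loc_{d_j}\Big)(\BT_i,\BE_i).
\]

\section{Wall-crossing for Gieseker spaces}

\begin{thm}\label{wall}
For every $m\geq1$, we have
\[
\langle\tau_J\mid\beta\rangle^m_{n,l}=\sum_{k\geq0}\frac1{k!}\sum_{J=J_0\sqcup\dots\sqcup J_k}\Big\langle\tau_{J_0}\ \Big|\ \beta\cdot\prod_{i=1}^kI_m(J_i)_{l+i}\Big\rangle^{m-1}_{n-km,\,l+k},
\]
where the subsets $J_i$ may be empty.
\end{thm}

The sum is finite by Bogomolov's inequality. The proof occupies Section \ref{proofsec}.

\begin{cor}\label{wallcor}
Tautological integrals on the Gieseker space are given by
\[
\int_{[M_n]^\vir}\tau_J=\sum_{k\geq0}\frac1{k!}\sum_{\substack{n_1,\dots,n_k\geq1\\J=J_0\sqcup\dots\sqcup J_k}}\int_{[B_{n-\sum n_i,\,k}]^\vir}\tau_{J_0}\cdot\prod_{i=1}^kI_{n_i}(J_i)_i .
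\]
\end{cor}

\begin{proof}
Apply Theorem \ref{wall} successively, from $m\gg0$ down to $m=1$. The insertions created at one wall are marking classes at the later walls. If $k_m$ markings are created at the wall $m$, the coefficient is $\prod_m1/k_m!$. The same terms are given by $k!/\prod_mk_m!$ sequences $(n_1,\dots,n_k)$.
\end{proof}

\begin{cor}
If $\sum_j\max(d_j-2,0)<2r-2$, then
\[
\int_{[M_n]^\vir}\tau_J=\int_{[B_n(X)]^\vir}\tau_J.
\]
In particular, for $r\geq2$ the two spaces have the same Donaldson invariants, that is, the same integrals of polynomials in the classes $\tau_2(\gamma)$.
\end{cor}

\begin{proof}
All $I$-functions have negative degree, so they vanish by Lemma \ref{Ilemma}.
\end{proof}

For $r=1$ and $\Lambda=\CO_X$, the space $M_n$ is the Hilbert scheme of points. The space $B_{n,k}$ is $X[k]$ for $n=0$, and it is empty otherwise. By \cite[Lemma 9.1]{Nes}, the Chern roots of $\BT_i$ are those of $T_X$ shifted by $-\psi_i$. So Corollary \ref{wallcor} becomes \cite[Corollary 5.2]{Nes} for projective surfaces.

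\section{Proof of Theorem \ref{wall}}\label{proofsec}

We construct a proper family over $\BA^1$ whose general fibre is $M^m_{n,l}$. Its special fibre is a union of bundles over the spaces $M^{m-1}_{n-km,l+k}$.

\subsection{Scaled bubbles}
Let $\FF'$ be the stack of marked FM degenerations with a chosen set of unmarked end bubbles, which we call critical. In families, the choice is required to be locally constant along each branch of the boundary. This stack is \'etale over $\FF_l$. In an $m$-semistable sheaf, a bubble is critical exactly if its subtree is unmarked of charge $m$. This condition is locally constant along branches, so we have a map $\CM^m_{n,l}\to\FF'$.

Let $t$ be the coordinate on $\BA^1$. Define $\FD\to\FF'\times\BA^1$ by adjoining, for each critical branch $D_v=\{s_v=0\}$, a section $y_v$ of $\CO(-D_v)$ such that
\begin{equation}\label{scale}
s_vy_v=t.
\end{equation}
Where $s_v$ is invertible, $y_v$ is determined by (\ref{scale}). So the local definitions glue. In a smooth chart the $s_v$ are part of a coordinate system. Hence $\FD$ is a local complete intersection, flat over $\BA^1$. Its fibre $\FD_1$ is $\FF_l$. Its fibre $\FD_0$ is reduced, and locally it is the union of the smooth pieces
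\[
\{s_v=0\text{ for }v\in S,\quad y_v=0\text{ for }v\notin S\},
\]
where $S$ runs over the sets of critical branches.

Let $\FE_k$ be the stack of objects of $\FF'$ with an ordered choice of $k$ distinct critical bubbles $v_1,\dots,v_k$, and elements $y_i$ of the duals $N_i^\vee$ of their normal lines. It is smooth. Setting $y_v=0$ for the other critical bubbles defines a finite unramified map $\iota_k\colon\FE_k\to\FD_0$. By the local description,
\begin{equation}\label{cycle}
[\FD_0]=\sum_{k\geq0}\frac1{k!}\,\iota_{k*}[\FE_k].
\end{equation}

\subsection{The degeneration}

\begin{defn}
Let $\CY\subset\CM^m_{n,l}\times_{\FF'}\FD$ be defined by the following condition: if $t=0$, every point of length $m$ lies on a critical bubble $v$ with $y_v\neq0$.
\end{defn}

This condition is open. Indeed, the points of length $m$ form a closed subset of the universal family, which lies in the smooth locus. Over $t=0$, the inequality $y_v\neq0$ forces $s_v=0$ nearby. So lying on such a bubble is an open condition on these points, and we conclude by properness of the universal family.

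The stack $\CY$ is of finite type, and its fibres over $t\neq0$ are $M^m_{n,l}$. Put $Y_k=\CY\times_\FD\FE_k$.

\begin{lemma}\label{components}
There is a morphism $Y_k\to M^{m-1}_{n-km,l+k}$ which identifies $Y_k$ with the fibre product of the $k$ bundles with fibre $\overline\sM_m$ associated to $(\BT_{l+i},\BE_{l+i})$, $i=1,\dots,k$. The virtual pullback of $[\FE_k]$ to $Y_k$ is the smooth pullback of $[M^{m-1}_{n-km,l+k}]^\vir$.
\end{lemma}

\begin{proof}
Remove the $k$ chosen bubbles, and replace each of them by a marking at its attaching point. The remaining sheaf $E'$ has lengths at most $m-1$, by the definition of $\CY$. Its unmarked end bubbles have charge at least $m$, and condition (2) of Definition \ref{stab} is unchanged. So $E'$ is $(m-1)$-stable. Conversely, attaching $k$ bubbles of charge $m$ to an $(m-1)$-stable sheaf gives an $m$-semistable one.

By (FM2), the extra data at the $i$-th new marking are a line $N$, a torsor $A$ under $\BT_{l+i}\otimes N^\vee$, an element $y\in N^\vee$, and a sheaf of charge $m$ on the completion of $A$, framed by $\BE_{l+i}$. Choose frames of $\BT_{l+i}$ and $\BE_{l+i}$, and a basis $e$ of $N$. Choose the origin of $A$ such that the sheaf is centred. We get a point $(F,y(e))$ of $\sM^c_m\times\BA^1$. Replacing $e$ by $ce$ dilates $F$ by $c$ and multiplies $y(e)$ by $c$. A sheaf of charge $m$ has a point of length $m$ exactly if it is constant. So the condition defining $\CY$ removes $\sM^0_m\times0$, and the fibre is $\overline\sM_m^{\,k}$. This description holds in families.

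Restriction to the remaining components is also a morphism of the derived stacks of sheaves over $\FE_k$. By Lemma \ref{coh}, its relative tangent complex is
\[
\bigoplus_{i=1}^kR\Hom(E_{v_i},E_{v_i}(-1))[1],
\]
a vector bundle in degree zero. The map $\FE_k\to\FF_{l+k}$ is smooth, by (FM2). Hence the morphism of the lemma is smooth as a morphism of quasi-smooth derived stacks, and it pulls back virtual classes.
\end{proof}

\subsection{Properness of the degeneration}

\begin{prop}\label{Yproper}
The stack $\CY$ is Deligne--Mumford and proper over $\BA^1$.
\end{prop}

\begin{proof}
By Lemma \ref{components} and Theorem \ref{proper}, each $Y_k$ is a proper Deligne--Mumford stack. The finite maps $Y_k\to\CY_0$ are jointly surjective. So $\CY_0$ has finite stabilisers and is proper. It follows that $\CY$ is Deligne--Mumford.

It remains to check the valuative criterion for $t\in R\setminus\{0\}$ and a $K$-point of $M^m_{n,l}$. If $t$ is a unit, this is Theorem \ref{proper}. Let $\nu(t)>0$. By (\ref{scale}), an extension to $\CY$ is the same as an $m$-semistable family such that
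\begin{enumerate}
\item[(i)] $\nu(s_v)\leq\nu(t)$ for every critical bubble $v$,
\item[(ii)] every point of length $m$ of the special fibre lies on a critical bubble with $\nu(s_v)=\nu(t)$.
\end{enumerate}

\emph{Existence.} Take the limit in $M^m_{n,l}$. At each point of length $m$, apply Proposition \ref{bubble} with
\[
\nu(s)=\min(\lambda,\nu(t)).
\]
The old bubbles remain non-constant, and the new ones are critical. So the family is $m$-semistable and satisfies (i). If a new bubble contains a point of length $m$, it is constant. Then $\nu(s)<\lambda$, so $\nu(s)=\nu(t)$, and (ii) holds.

\emph{Uniqueness.} Let $(\CW_i,\CE_i)$, $i=1,2$, be two extensions. Their stalks at $\eta$ agree, as in the proof of Theorem \ref{proper}. Consider the common model $\CW$ of Section \ref{unique}. By Lemma \ref{compare}, contracting the critical bubbles of $\CW_1$ and of $\CW_2$ gives the same model $\CW^-$. By (a) and (ii), $\CW_i$ has a critical bubble over a smooth point $x$ of $\CW^-$ if and only if the preimage of $x$ in $W$ has weight $m$. This condition does not depend on $i$.

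Let $v_1,v_2$ be the critical bubbles over such a point, viewed as bubbles of $W$. Let $s_1,s_2$ be their smoothing parameters in $\CW_1,\CW_2$. The subtrees of $v_1$ and $v_2$ both carry the whole weight $m>0$, so one contains the other. Suppose $v_2$ is a proper descendant of $v_1$. Then
\[
\nu(s_1)<\nu(s_2)\leq\nu(t),
\]
by (FM3) and (i). The subtree of $v_2$ is contracted to a point of the bubble $v_1$ of $W_1$, and this point has length $m$, by (a). This contradicts (ii). By symmetry, $v_1=v_2$. Thus $\CW_1=\CW_2$, and the sheaves agree by Lemma \ref{poles}(1).
\end{proof}

\subsection{Conclusion of the proof}
The obstruction theory of Theorem \ref{smooth} pulls back to a perfect obstruction theory of $\CY\to\FD$. Let $[\CY]^\vir$ be the virtual pullback of $[\FD]$. Virtual pullback commutes with Gysin maps and with finite pushforwards \cite{Man}. So the restriction of $[\CY]^\vir$ to $t=1$ is $[M^m_{n,l}]^\vir$. By (\ref{cycle}), its restriction to $t=0$ is the sum of the pushforwards of $[Y_k]^\vir/k!$. The classes $\tau_J$ and $\beta$ are defined on $\CY$. Proposition \ref{Yproper} therefore gives
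\begin{equation}\label{degen}
\langle\tau_J\mid\beta\rangle^m_{n,l}=\sum_{k\geq0}\frac1{k!}\int_{[Y_k]^\vir}\tau_J\cdot\beta .
\end{equation}

The chosen bubbles are unmarked, so on $Y_k$ the class $\beta$ is pulled back from $M^{m-1}_{n-km,l+k}$. The map $q$ contracts the $i$-th chosen bubble to the point $\ev_{l+i}$. By additivity over components,
\[
\tau_d(\gamma)|_{Y_k}=\tau_d(\gamma)'+\sum_{i=1}^k\ev_{l+i}^*\gamma\cdot\tau^\loc_{d,i},
\]
where $\tau_d(\gamma)'$ is pulled back from $M^{m-1}_{n-km,l+k}$, and $\tau^\loc_{d,i}$ is the class $\tau^\loc_d$ on the $i$-th $\overline\sM_m$-bundle. Expanding the product $\tau_J$ gives a sum over decompositions $J=J_0\sqcup\dots\sqcup J_k$.

Finally, we integrate along the fibres of Lemma \ref{components}. The fibre integral over an associated bundle is the equivariant integral over its fibre, evaluated on the Chern roots of the structure bundles. By Lemma \ref{Ilemma}, the $i$-th factor contributes $I_m(J_i)_{l+i}$. Substituting this into (\ref{degen}) proves Theorem \ref{wall}. \qed

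\end{document}
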